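\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}{|\mspace{-1mu}|\mspace{-1mu}|}

\title{Trimmed Spline Spaces\\Resolve Waves up to the Nyquist Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

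\begin{document}
\maketitle

\begin{abstract}
We determine the mesh size and the degree that a trimmed spline space needs for the Helmholtz equation at large wavenumber $k$. The splines have degree $p$ and maximal regularity on a uniform grid with $G$ elements per wavelength, and a smooth boundary cuts the grid arbitrarily. For every $G>2$ we prove that the Galerkin method for the impedance problem is quasi-optimal, uniformly in $k$, if $(G-1)^p\geq k^t$ with $t>1$. For plane wave data the error tends to zero already if $t>1/2$. The bound on $G$ and the exponents in the error estimates are sharp. We also treat sound-soft and sound-hard obstacles, and all Laplace eigenvalues below any fixed fraction of the Nyquist frequency. The main tool is an extension theorem that carries Helmholtz solutions across a curved boundary with almost no increase in frequency or in norm.
\end{abstract}

\section{Introduction}

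\paragraph{Contributions.}
A principal reason for using smooth splines is their accuracy per degree of freedom. On an infinite uniform grid, splines of high degree represent every wave that has more than two grid points per wavelength, which is the Nyquist limit. In an immersed method the domain is cut out of such a grid. The theory of the resulting trimmed spaces, including the extended spaces of Burman, Hansbo, Larson and Larsson \cite{BHLL}, describes a fixed solution on finer and finer meshes. It does not say whether the resolution of the splines survives trimming. We prove that it does, on every smooth domain and for every position of the grid.

Let $k$ be the wavenumber, $h$ the mesh size, and $G=2\pi/(kh)$ the number of elements per wavelength. Asymptotically, $G$ is also the number of unknowns per wavelength in each direction. Suppose that
\begin{equation}\label{eq:law}
\boxed{G>2,\qquad p\geq t\,\frac{\log k}{\log (G-1)}}
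\end{equation}
For the Helmholtz equation with an impedance condition we obtain the following results.
\begin{itemize}
\item If $t>1$, the Galerkin method is quasi-optimal with a constant independent of $k$. Thus there is no pollution effect (Theorem~\ref{thm:main}).
\item If $t>1/2$, the error for plane wave boundary data is $O(k^{-t+\eps}+k^{1-2t+\eps})$ for every $\eps>0$ (Corollary~\ref{cor:plane}).
\item Neither term in this error bound can be improved by a power of $k$ for plane wave data in general. With the smallest degree allowed by \eqref{eq:law}, uniform quasi-optimality fails for every $0<t<1$. If $G<2$, there are plane waves that cannot be approximated (Section~\ref{sec:sharp}).
\end{itemize}
The upper bounds extend to domains with obstacles whenever the solution operator is polynomially bounded. We also prove that a fraction of the discrete Laplace eigenvalues arbitrarily close to $\pi/4$ in two dimensions, and $\pi/6$ in three, is accurate to any prescribed power of $h$ (Theorem~\ref{thm:eig}). All results hold both for the full trimmed space and for the extended space of \cite{BHLL}. No refinement is needed at the boundary.

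The difficulty is that Fourier analysis applies only after the solution has been extended to $\IR^d$. Higher order reflections increase its frequency by a fixed factor, and a simple reflection in a curved boundary destroys its smoothness. We show that a Helmholtz solution with band-limited data agrees, up to any power of $1/k$, with a function whose Fourier transform is supported in the ball of radius $(1+\eps)k$ and whose norm is larger by at most $Ck^\eps$. The same holds for sums of eigenfunctions (Theorems~\ref{thm:ext} and~\ref{thm:exteig}).

\paragraph{Previous Work.}
Extended B-splines, combined with a weight function for Dirichlet conditions, are due to H\"ollig, Reif and Wipper \cite{HRW}. Other stabilizations by polynomial extension are analyzed in \cite{BPV,BHL,BHLL} for fixed degree, and degree-explicit stability of cut Nitsche methods is studied in \cite{BHLL26}. The spectral accuracy of smooth splines was observed and explained by dispersion analysis in \cite{CRBH,HRS}. It has been proved on intervals and boxes \cite{SMS,MSS}, and the underlying Fourier calculation is classical \cite{Schoenberg}.

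For the pollution effect we refer to \cite{BS}. Melenk and Sauter \cite{MS10,MS11} proved that fitted $hp$ finite elements are quasi-optimal if $kh/p\leq c_1$ and $p\geq c_2\log k$, and \cite{GLSW,BCM} extend this to general scattering problems. These are the results closest to ours. They assume analytic boundaries, and they hold for a sufficiently small $c_1$ and a sufficiently large $c_2$. On an infinite grid, dispersion analysis gives the threshold of $\pi$ unknowns per wavelength for $C^0$ elements \cite{Ainsworth}. We know of no earlier theorem on a general domain, fitted or unfitted, that identifies the constants in such a resolution condition.

Two ideas in the proofs are borrowed. The duality argument in Section~\ref{sec:app} is the elliptic projection argument of Feng and Wu \cite{FW}, in the form with a spectral cutoff given by Galkowski and Spence \cite{GS}. The multiplier in Lemma~\ref{lem:flat} is Carleman's quenching function \cite{Carleman}.

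\paragraph{Outline.}
Section~2 defines the spaces. Section~3 treats spline approximation of band-limited functions. Section~4 contains the extension theorems and the resulting approximation estimate. Section~5 applies them to the Helmholtz and eigenvalue problems, and Section~6 proves the lower bounds.

\section{Spline Spaces}

\begin{itemize}
\item Let $\Omega\subset\IR^d$, $d\geq2$, be a bounded domain with $C^\infty$ boundary. Let $\Gamma_D$ be a possibly empty union of components of $\partial\Omega$. Functions are complex valued, and
\begin{equation}
V=\{v\in H^1(\Omega): v|_{\Gamma_D}=0\},\qquad
\tn v\tn^2=\|v\|_\Omega^2+k^{-2}\|\nabla v\|_\Omega^2
\end{equation}
Here $\|\cdot\|_\omega$ is the norm in $L^2(\omega)$. The subscript is omitted for $\omega=\IR^d$.

\item Fix $G>2$ and let $h=2\pi/(Gk)$. The elements are the cubes of the grid $h\IZ^d$. The domain may be placed in this grid by any rigid motion, which may depend on $k$. Let $B_p$ be the $(p+1)$-fold convolution of the indicator function of $[0,1]$, and define the B-splines
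\begin{equation}
\varphi_j(x)=\prod_{l=1}^dB_p(x_l/h-j_l),\qquad j\in\IZ^d
\end{equation}

\item An element is active if it meets $\Omega$. Let $I$ be the set of $j$ for which $\supp\varphi_j$ contains an active element. The trimmed spline space is
\begin{equation}
V_{h,p}=\Span\{\varphi_j|_\Omega:j\in I\}
\end{equation}
Its dimension is $(1+o(1))|\Omega|h^{-d}$ if $ph\to0$.

\item We recall the discrete extension of \cite{BHLL}. Fix $\gamma_0\in(0,1]$. An active element $T$ is large if $|T\cap\Omega|\geq\gamma_0h^d$, and small otherwise. For small $h$ one can assign to each small element $T$ a large element $S_h(T)$ with
\begin{equation}\label{eq:Sh}
\diam(T\cup S_h(T))\leq C_Sh
\end{equation}
see \cite[Lemma 2.4]{BHL}. Let $I^L$ be the set of $j$ for which $\supp\varphi_j$ contains a large element, and let $I^S=I\setminus I^L$. For a spline $s=\sum_jc_j\varphi_j$ set
\begin{equation}
E_hs=\sum_{j\in I^L}c_j\varphi_j+\sum_{j\in I^S}\widetilde c_j\varphi_j
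\end{equation}
To obtain $\widetilde c_j$, take for each active $T\subset\supp\varphi_j$ the polynomial that agrees with $s$ on $S_h(T)$, and read off the coefficient of $\varphi_j$ in its B-spline expansion. Then $\widetilde c_j$ is a fixed convex combination of these numbers. This is the operator of \cite{BHLL} for weights that leave the large coefficients unchanged. Its range on $\Omega$ is the extended space $V^E_{h,p}$.

\item Dirichlet conditions are imposed by a weight, as in \cite{HRW}. Fix a real $w\in C_c^\infty(\IR^d)$ with $w>0$ on $\overline\Omega\setminus\Gamma_D$, with $w=0$ and $\nabla w\neq0$ on $\Gamma_D$, and with $w=1$ on some ball in $\Omega$. If $\Gamma_D=\emptyset$, take $w=1$ on $\Omega$. The discrete space is either of
\begin{equation}
\boxed{V_h=wV^E_{h,p}\qquad\text{or}\qquad V_h=wV_{h,p}}
\end{equation}
Both are subspaces of $V$. We write $d_h(u)=\inf_{v\in V_h}\tn u-v\tn$.
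\end{itemize}

The notation $A\lesssim B$ means that $A\leq CB$ for all $k\geq k_0$. The numbers $C$ and $k_0$ may depend on $\Omega$, $w$, $G$, $C_S$, the coefficient $\beta$ introduced below, and the fixed exponents and tolerances in the statement. They do not depend on $k$, $p$, or the position of the grid. Tolerances $\eps$ belong to $(0,1]$.

\section{Interpolation}

\subsection{Definitions}
\begin{itemize}
\item With $\widehat g(\xi)=\int g(x)e^{-i\xi\cdot x}\,dx$, the functions of band $b$ form the space
\begin{equation}
\PW_b=\{g\in L^2(\IR^d):\widehat g(\xi)=0\text{ for }|\xi|>b\}
\end{equation}
\item For $g\in\PW_{\pi/h}$ let $\pi_hg=\sum_jc_j\varphi_j$ be the spline whose Fourier transform equals $\widehat g$ on $[-\pi/h,\pi/h]^d$. That is,
\begin{equation}
\boxed{\sum_jc_je^{-ihj\cdot\xi}=\widehat g(\xi)/\widehat\varphi_0(\xi),\qquad \xi\in[-\pi/h,\pi/h]^d}
\end{equation}
Since $\widehat B_p(\xi)=((1-e^{-i\xi})/(i\xi))^{p+1}$, Parseval's identity gives
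\begin{equation}\label{eq:coef}
h^{d/2}\|c\|_{\ell^2}\leq(\pi/2)^{d(p+1)}\|g\|
\end{equation}
\end{itemize}

\subsection{Properties}

\begin{lem}[Interpolation Error]\label{lem:interp}
Let $0<\theta<\theta_1<\pi$ and $q=\theta_1/(2\pi-\theta_1)$. For $p\geq2$ and $g\in\PW_{\theta/h}$,
\begin{equation}
\boxed{\tn w(g-\pi_hg)\tn\lesssim q^p\big(\|wg\|+k^{-1}\|g\|\big)}
\end{equation}
\end{lem}
\begin{proof}
First take $h=1$. For $\xi\in[-\pi,\pi]^d$ and $n\in\IZ^d$, the Fourier transform of $\pi_hg$ at $\xi+2\pi n$ is $r_n(\xi)\widehat g(\xi)$, where
\begin{equation}
r_n(\xi)=\prod_{l:\,n_l\neq0}\Big(\frac{\xi_l}{\xi_l+2\pi n_l}\Big)^{p+1}
\end{equation}
Choose $\chi\in C_c^\infty((-\theta_1,\theta_1)^d)$ equal to one on $[-\theta,\theta]^d$, and define $K_n$ by $\widehat K_n=\chi r_n$. Then
\begin{equation}
\pi_hg-g=\sum_{n\neq0}e^{2\pi in\cdot x}\,(K_n*g)
\end{equation}
On the complex polydisc $|\xi_l|\leq\theta_1$ we have $|r_n|\leq q^p\prod_l\max(1,|n_l|)^{-3}$ for $n\neq0$. By Cauchy's estimates, each Schwartz seminorm of $K_n$ satisfies the same bound up to a constant independent of $n$ and $p$. Set $K=\sum_{n\neq0}((1+2\pi|n|)|K_n|+|\nabla K_n|)$. After scaling to general $h$,
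\begin{equation}
|g-\pi_hg|+h|\nabla(g-\pi_hg)|\leq K*|g|,\qquad \int(1+|x|/h)K(x)\,dx\lesssim q^p
\end{equation}
The result follows from $|w(x)|\leq|w(y)|+C|x-y|$, Young's inequality, and $h\sim k^{-1}$.
\end{proof}

The discrete extension may change the small coefficients by an amount exponential in $p$. The next lemma shows that this has almost no effect on $\Omega$.

\begin{lem}[Effect of the Discrete Extension]\label{lem:Eh}
There is a constant $C_1$ such that, for $p\geq2$ and $g\in\PW_{\pi/h}$,
\begin{equation}
\boxed{\tn w(\pi_hg-E_h\pi_hg)\tn\lesssim\frac{C_1^p}{p!}\,\|g\|}
\end{equation}
\end{lem}
\begin{proof}
On $\Omega$ we have $\pi_hg-E_h\pi_hg=\sum_{j\in I^S}(c_j-\widetilde c_j)\varphi_j$.

The B-spline coefficients of a polynomial of degree $p$ in each variable form a polynomial of the same degree in the index. By \eqref{eq:Sh}, the numbers averaged in $\widetilde c_j$ are therefore obtained by extrapolating $c$ from a block of $(p+1)^d$ indices by at most $C_S$ steps in each direction. For a univariate polynomial $P$ of degree $p$ and an integer $n\geq0$, Newton's formula gives
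\begin{equation}
|P(n)|=\Big|\sum_{l\leq p}\binom nl\Delta^lP(0)\Big|\leq3^n\max_{0\leq l\leq p}|P(l)|
\end{equation}
Negative $n$ are treated by symmetry. Hence $|\widetilde c_j|\leq3^{d(p+C_S)}\max\{|c_l|:|l-j|_\infty\leq p+C_S\}$, and so $\|c-\widetilde c\|_{\ell^2(I^S)}\leq C^p\|c\|_{\ell^2}$.

Let $j\in I^S$, and let $T\subset\supp\varphi_j$ be active. The large element $S_h(T)$ is not contained in $\supp\varphi_j$. Thus every point of $T$ is within distance $C_Sh$ of the boundary of this support, and one factor of $\varphi_j$ is evaluated within distance $C_S$ of an endpoint of $[0,p+1]$. The function $B_p$ is symmetric, and
\begin{equation}
0\leq B_p(x)\leq\min\Big(1,\frac{x^p}{p!}\Big),\qquad B_p'(x)=B_{p-1}(x)-B_{p-1}(x-1),\qquad x\geq0
\end{equation}
Therefore $|\varphi_j|+h|\nabla\varphi_j|\leq C^p/p!$ on $\Omega$. Each support has volume $(p+1)^dh^d$, and at most $(p+1)^d$ supports contain a given element. The lemma now follows from \eqref{eq:coef}.
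\end{proof}

\section{Extension}

\subsection{Definitions}
\begin{itemize}
\item We measure how well a function on $\Omega$ extends to a function of band $bk$ by
\begin{equation}
\boxed{\mcN_1(u;b,N)=\inf_{g\in\PW_{bk}}\big(\|g\|+k^N\tn u-g\tn\big)}
\end{equation}
The quantity $\mcN_0$ is defined in the same way with $\|u-g\|_\Omega$ in place of $\tn u-g\tn$. Both are seminorms in $u$, decrease with $b$, and increase with $N$. Also $\mcN_0\leq\mcN_1$.

\item Fix a real $\beta\in C^\infty(\partial\Omega)$. For $\mu\in[0,2]$ let
\begin{equation}
a_\mu(u,v)=k^{-2}(\nabla u,\nabla v)_\Omega-\mu^2(u,v)_\Omega-ik^{-1}(\beta u,v)_{\partial\Omega}
\end{equation}
By the multiplicative trace inequality, $|a_\mu(u,v)|\lesssim\tn u\tn\,\tn v\tn$. All estimates below are uniform in $\mu$.

\item Let $\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of $-\Delta$ with Dirichlet conditions on $\Gamma_D$ and Neumann conditions elsewhere. Let $\mcE(\nu)$ be the span of the eigenfunctions with $\lambda_j\leq\nu^2k^2$.

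\item Given $\sigma\in(0,1/2]$, put $r=k^{-\sigma}$. Choose a smooth partition of unity on $\overline\Omega$ with $O(k^{d\sigma})$ members. Each member $\psi$ is supported in a ball $B(x_\psi,r/4)$ with $x_\psi\in\overline\Omega$, and $|\partial^\alpha\psi|\leq C_\alpha r^{-|\alpha|}$. We attach to $\psi$ a chart $X$ on a ball $B_R=B(0,R)$ and a model domain $D$.

If $B(x_\psi,r)\subset\Omega$, let $X(y)=x_\psi+y/k$, $R=kr$, and $D=\IR^d$.

Otherwise, place the origin at a boundary point nearest to $x_\psi$. Rotate so that $\Omega$ is locally given by $x_d>\phi(x')$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. Let
\begin{equation}
X(y)=\big(y'/k,\ y_d/k+\phi(y'/k)\big),\qquad R=8kr,\qquad D=\{y_d>0\}
\end{equation}
In both cases, $\supp\psi\subset X(B_{R/2})$ and $X(B_R\cap D)=X(B_R)\cap\Omega$ for large $k$.

\item The pullback $X^*u=k^{-d/2}u\circ X$ preserves $L^2$ norms and turns $\tn\cdot\tn$ into a norm uniformly equivalent to the $H^1$ norm. Its inverse is denoted by $X_*$.

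\item A function $\chi\in C_c^\infty(B_R)$ is \emph{slowly varying} if $|\partial^\alpha\chi|\leq C_\alpha R^{-|\alpha|}$ for all $\alpha$, uniformly in $k$ and in the chart. For example, $\psi\circ X$ is slowly varying.
\end{itemize}

\subsection{Properties}

\begin{lem}[Localization]\label{lem:loc}
Let $b\leq4$ and $\delta>0$, and let $\chi$ be slowly varying. Then
\begin{enumerate}
\item[(i)] $\chi g\in\PW_{b+\delta}$ for $g\in\PW_b$,
\item[(ii)] $\chi X^*g\in\PW_{b+\delta}$ for $g\in\PW_{bk}$,
\item[(iii)] $X_*(\chi g)\in\PW_{(b+\delta)k}$ for $g\in\PW_b$,
\end{enumerate}
in each case up to a remainder whose $H^1(\IR^d)$ norm is at most $C_Lk^{-L}\|g\|$ for every $L$. The band-limited part has $L^2$ norm $\lesssim\|g\|$.
\end{lem}
\begin{proof}
After scaling and a rigid motion, each function has the form $v=\widetilde\chi\,(g\circ\Psi)$ with $g\in\PW_b$. Here $\widetilde\chi$ satisfies the bounds of a slowly varying function and is supported in $B_{2R}$. The map $\Psi$ is the identity or $\Psi(y)=(y',y_d\pm k\phi(y'/k))$. It preserves measure, so $\|v\|\lesssim\|g\|$. Moreover,
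\begin{equation}
\widehat v(\eta)=(2\pi)^{-d}\int_{|\xi|\leq b}\widehat g(\xi)\int\widetilde\chi(y)e^{i(\xi\cdot\Psi(y)-\eta\cdot y)}\,dy\,d\xi
\end{equation}
On $B_{2R}$ we have $|\nabla\Psi-I|\lesssim k^{-\sigma}$ and $|\partial^\alpha\nabla\Psi|\leq C_\alpha R^{-|\alpha|}$. For $|\eta|>b+\delta$, the gradient of the phase therefore has length $\gtrsim1+|\eta|$. After $L$ integrations by parts, the inner integral is bounded by $C_LR^{d-L}(1+|\eta|)^{-L}$. Since $\|\widehat g\|_{L^1}\lesssim\|g\|$ and $R\geq k^{1/2}$, the part of $v$ with frequencies $|\eta|>b+\delta$ is a remainder of the stated size.
\end{proof}

The central step is an extension result for constant coefficients.

\begin{lem}[Extension from a Half Space]\label{lem:flat}
Let $0<\gamma<1$, $\delta=\gamma^4/320$, $\mu\in[0,2]$, and $\beta_0\in\IR$. Let $D$ be $\{y_d>0\}$ or $\IR^d$, and let $W$ be $H^1(D)$ or $H_0^1(D)$. Suppose that $z\in W$ satisfies
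\begin{equation}\label{eq:flat}
\begin{split}
&(\nabla z,\nabla v)_D-\mu^2(z,v)_D-i\beta_0(z,v)_{\partial D}\\
&\qquad=(f_0,v)_D+\sum_{l=1}^d(f_l,\partial_lv)_D+(f_{d+1},v)_{\partial D}
\end{split}
\end{equation}
for all $v\in W$, where boundary terms are absent if $D=\IR^d$. Suppose that $f_l=g_l+e_l$ with $g_l\in\PW_{\mu+\delta}$, and put
\begin{equation}
A=\|z\|_{H^1(D)}+\sum_{l=0}^{d+1}\|g_l\|,\qquad
\eta=\sum_{l=0}^d\|e_l\|_D+\|e_{d+1}\|_{\partial D}
\end{equation}
Then for every $M\geq0$ there is $\widetilde z\in\PW_{\mu+\gamma}$ such that
\begin{equation}
\boxed{\|z-\widetilde z\|_{H^1(D)}+e^{-M}\|\widetilde z\|\leq C\big(\eta+e^{-(1-\gamma)M}A\big)}
\end{equation}
where $C$ depends only on $d$ and $\gamma$.
\end{lem}
\begin{proof}
Put $b=\mu+\delta$ and $\kappa=e^{-(1-\gamma)M}$. We treat the half space first.

\emph{Step 1: High tangential frequencies.} Split $z=z^\flat+z^\sharp$ into the parts with tangential frequencies $|\xi'|\leq b$ and $|\xi'|>b$. Both belong to $W$. Take $v=z^\sharp$ in \eqref{eq:flat}. The terms containing $g_l$ vanish by orthogonality. Taking real parts gives
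\begin{equation}
\frac{b^2-\mu^2}{1+b^2}\|z^\sharp\|_{H^1(D)}^2\leq\|\nabla z^\sharp\|_D^2-\mu^2\|z^\sharp\|_D^2\leq C\eta\|z^\sharp\|_{H^1(D)}
\end{equation}
Hence $\|z^\sharp\|_{H^1(D)}\leq C\eta$. Let $Z$ be the even extension of $z^\flat$. By \eqref{eq:flat},
\begin{equation}\label{eq:Z}
(-\Delta-\mu^2)Z=g+e\quad\text{in }D
\end{equation}
where $g=g_0-\sum_{l=1}^d\partial_lg_l\in\PW_b$, $\|g\|\leq CA$, and $\|e\|_{H^{-1}(\IR^d)}\leq C\eta$. These functions, and all those in the remaining steps, have tangential frequencies in $|\xi'|\leq b$.

\emph{Step 2: A one-sided multiplier.} Let $F(\xi',\zeta)$ be bounded and holomorphic in $\im\zeta>0$. Let $\Op(F)$ be the Fourier multiplier given by its boundary values at $\zeta=\xi_d$. By the Paley--Wiener theorem, $\Op(F)$ preserves support in $\{y_d\leq0\}$. Consequently,
\begin{equation}\label{eq:onesided}
(\Op(F)v)|_D\ \text{ depends only on }\ v|_D,\qquad v\in H^{-1}(\IR^d)
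\end{equation}
Put $s_0=(b^2-|\xi'|^2)^{1/2}$ and $s=s_0+\gamma/2$. With the principal logarithm, define
\begin{equation}
H(\xi',\zeta)=\exp\Big(-M+\frac{iM}{\pi}\log\frac{s-\zeta}{s+\zeta}\Big)
\end{equation}
This function is holomorphic in $\zeta$ off the real rays $|\zeta|\geq s$, and
\begin{equation}
|H|=\exp\Big(-M-\frac M\pi\arg\frac{s-\zeta}{s+\zeta}\Big)
\end{equation}
In the upper half plane, $e^{-M}\leq|H|\leq1$. The boundary values have modulus $e^{-M}$ for $|\xi_d|<s$ and modulus one for $|\xi_d|>s$.

Let $\tau=\gamma^2/8$, and let $\mcU$ be the closed complex $2\tau$-neighborhood of $[-s_0,s_0]$. On $\mcU$ we have $\re(s\pm\zeta)\geq\gamma/4$ and $|\im\zeta|\leq\gamma^2/4$. Thus $|\arg(s\pm\zeta)|\leq\gamma$, and
\begin{equation}\label{eq:Hsmall}
|H|\leq\kappa\quad\text{on }\mcU
\end{equation}

\emph{Step 3: Division by the symbol.} The symbol of $-\Delta-\mu^2$ is $\zeta^2-\zeta_0^2$, where $\zeta_0^2=\mu^2-|\xi'|^2$. The roots $\pm\zeta_0$ either lie in $[-s_0,s_0]$ or are imaginary with $|\zeta_0|^2\leq b^2-\mu^2\leq5\delta=\tau^2$. The segment joining them therefore lies in $\mcU$, at distance at least $\tau$ from $\partial\mcU$.

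Let $\ell$ be the affine function of $\zeta$ that interpolates $(\zeta+i)H$ at $\pm\zeta_0$, in the Hermite sense if $\zeta_0=0$. By \eqref{eq:Hsmall} and Cauchy's estimates, its coefficients are bounded by $C\kappa$. Define
\begin{equation}
H_0=\frac{\ell(\zeta)}{\zeta+i},\qquad Q=\frac{H-H_0}{\zeta^2-\zeta_0^2}
\end{equation}
Both functions are holomorphic on $\mcU$ and in the upper half plane, and $|H_0|\leq C\kappa$ there. Outside the interior of $\mcU$ we have $|\zeta^2-\zeta_0^2|\geq c(1+|\zeta|^2)$. Using the maximum principle on $\mcU$, we obtain
\begin{equation}
|Q|\leq C\kappa\quad\text{on }\mcU,\qquad |Q|\leq\frac C{1+|\zeta|^2}\quad\text{for }\im\zeta>0
\end{equation}
By \eqref{eq:Z} and \eqref{eq:onesided},
\begin{equation}
\Op(H)Z=\Op(Q)g+\Op(Q)e+\Op(H_0)Z\quad\text{in }D
\end{equation}
The frequencies of $g$ satisfy $|\xi_d|\leq s_0$. The three terms on the right therefore have $H^1(\IR^d)$ norms at most $C\kappa A$, $C\eta$, and $C\kappa A$.

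\emph{Step 4: The extension.} Let $Y$ be the even extension of $(\Op(H)Z)|_D$. By Step~3, $\|Y\|_{H^1(\IR^d)}\leq C(\eta+\kappa A)$. Property \eqref{eq:onesided} applies to $1/H$, so
\begin{equation}
z^\flat=\Op(1/H)Y\quad\text{in }D
\end{equation}
Let $\widetilde z$ be the part of $\Op(1/H)Y$ with $|\xi_d|<s$. Its frequencies satisfy $|\xi|\leq b+\gamma/2\leq\mu+\gamma$, and $\|\widetilde z\|\leq e^M\|Y\|$. The remaining part has $H^1$ norm at most $\|Y\|_{H^1(\IR^d)}$, since $|H|=1$ on its frequencies. Together with Step~1, this proves the estimate.

If $D=\IR^d$, let $\widetilde z$ be the part of $z$ with $|\xi|\leq b$ and apply the argument of Step~1 to $z-\widetilde z$.
\end{proof}

\begin{thm}[Extension of Helmholtz Solutions]\label{thm:ext}
For every $N>0$ and $\eps$ there is $\delta\in(0,\eps]$ with the following property. If $u\in V$ and $f\in L^2(\Omega)$ satisfy $a_\mu(u,v)=(f,v)_\Omega$ for all $v\in V$, then
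\begin{equation}
\boxed{\mcN_1(u;\mu+\eps,N)\lesssim k^\eps\big(\tn u\tn+\mcN_0(f;\mu+\delta,N)\big)}
\end{equation}
\end{thm}
\begin{proof}
Choose an integer $J$ such that $\sigma=N/J\leq\eps/(2d)$. Starting from $\delta_J=\eps/2$, define
\begin{equation}
\gamma_j=\frac{\delta_{j+1}}{N+2},\qquad\delta_j=\frac{\gamma_j^4}{640},\qquad j=J-1,\dots,0
\end{equation}
and let $\delta=\delta_0$. By homogeneity, assume that $\tn u\tn+\mcN_0(f;\mu+\delta,N)=1$.

Fix a chart and write $U=X^*u$. Choose real slowly varying cutoffs $\chi_0,\dots,\chi_J$ with $\chi_j=1$ near $\supp\chi_{j+1}$ and $\chi_J=1$ on $B_{R/2}$. We prove by induction that there are $z_j\in\PW_{\mu+\delta_j}$ with
\begin{equation}\label{eq:ind}
\|z_j\|\lesssim k^{\delta_j},\qquad\|\chi_jU-z_j\|_{H^1(D)}\lesssim k^{-j\sigma}
\end{equation}
For $j=0$ take $z_0=0$.

Assume \eqref{eq:ind} for some $j<J$. Let $W=H_0^1(D)$ if the chart is centered on $\Gamma_D$, and $W=H^1(D)$ otherwise. For $v\in W$ supported in $B_R$, the equation for $u$ becomes
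\begin{equation}
(\mathsf A\nabla U,\nabla v)_D-\mu^2(U,v)_D-i(\widetilde\beta U,v)_{\partial D}=(X^*f,v)_D
\end{equation}
Here $\mathsf A=(k\nabla X)^{-1}(k\nabla X)^{-T}$, and $\widetilde\beta$ is $\beta$ multiplied by $(1+|\nabla\phi|^2)^{1/2}$. Both are smooth functions of $y'/k$, and $\mathsf A(0)=I$. Write $\chi=\chi_{j+1}$ and test with $\chi v$. It follows that $z=\chi U$ satisfies \eqref{eq:flat} with $\beta_0=\widetilde\beta(0)$ and
\begin{align}
f_0&=\chi X^*f-\nabla\chi\cdot\mathsf A\nabla U\\
(f_1,\dots,f_d)&=U\nabla\chi+\chi(I-\mathsf A)\nabla U\\
f_{d+1}&=i(\widetilde\beta-\beta_0)\chi U
\end{align}
In these expressions $U$ may be replaced by $\chi_jU$. Since $R^{-1}\leq k^{-\sigma}$ and $R/k\lesssim k^{-\sigma}$, every coefficient of $U$ or $\nabla U$ is $k^{-\sigma}$ times a slowly varying function.

Insert $\chi_jU=z_j+(\chi_jU-z_j)$. Apply Lemma~\ref{lem:loc}(i) to the terms containing $z_j$ or $\nabla z_j$, and Lemma~\ref{lem:loc}(ii) to the band-limited part of $f$. Since $(j+1)\sigma\leq N$, this yields decompositions $f_l=g_l+e_l$ with $g_l\in\PW_{\mu+2\delta_j}$ and
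\begin{equation}
A\lesssim k^{\delta_j},\qquad\eta\lesssim k^{-(j+1)\sigma}
\end{equation}
We apply Lemma~\ref{lem:flat} with $\gamma=\gamma_j$ and $M=((j+1)\sigma+\delta_{j+1})\log k$. The choice of parameters gives
\begin{equation}
\gamma_j\big((j+1)\sigma+\delta_{j+1}\big)+\delta_j\leq\gamma_j(N+2)=\delta_{j+1}
\end{equation}
and hence $e^{-(1-\gamma_j)M}A\lesssim k^{-(j+1)\sigma}$. Thus $z_{j+1}=\widetilde z$ satisfies \eqref{eq:ind} with $j+1$ in place of $j$.

Finally, sum the functions $X_*((\psi\circ X)z_J)$ over the $O(k^{d\sigma})$ charts. By Lemma~\ref{lem:loc}(iii) and \eqref{eq:ind}, we obtain $g\in\PW_{(\mu+\eps)k}$ with $\|g\|\lesssim k^{d\sigma+\eps/2}$ and $\tn u-g\tn\lesssim k^{d\sigma-N}$. Since $d\sigma\leq\eps/2$, the theorem follows.
\end{proof}

\begin{thm}[Extension of Sums of Eigenfunctions]\label{thm:exteig}
For every $N>0$, $\eps$, and $\nu\in(0,2]$,
\begin{equation}
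\boxed{\mcN_1(u;\nu+\eps,N)\lesssim k^\eps\|u\|_\Omega,\qquad u\in\mcE(\nu)}
\end{equation}
\end{thm}
\begin{proof}
Put $\tau=\eps/2$. For $\mu\in[0,2]$, let $\mcE_\mu$ be the span of the eigenfunctions with $|k^{-2}\lambda_j-\mu^2|\leq k^{-\tau}$. We claim that, for every integer $n\geq0$ and every $\gamma\in(0,1]$,
\begin{equation}\label{eq:window}
\mcN_1(u;\mu+\gamma,n\tau)\lesssim k^\gamma\|u\|_\Omega,\qquad u\in\mcE_\mu
\end{equation}
For $n=0$ take $g=0$ and use $\tn u\tn\lesssim\|u\|_\Omega$.

Suppose that the claim holds for $n$. With $\beta=0$, a function $u\in\mcE_\mu$ satisfies $a_\mu(u,v)=(k^{-\tau}u',v)_\Omega$ for some $u'\in\mcE_\mu$ with $\|u'\|_\Omega\leq\|u\|_\Omega$. Let $\delta\leq\gamma/2$ be given by Theorem~\ref{thm:ext} for the exponent $(n+1)\tau$ and the tolerance $\gamma/2$. By the definitions and the induction hypothesis,
\begin{equation}
\mcN_0(k^{-\tau}u';\mu+\delta,(n+1)\tau)\leq\mcN_1(u';\mu+\delta,n\tau)\lesssim k^{\gamma/2}\|u\|_\Omega
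\end{equation}
Theorem~\ref{thm:ext} now gives the claim for $n+1$.

Any $u\in\mcE(\nu)$ is an orthogonal sum of $O(k^\tau)$ functions from spaces $\mcE_\mu$ with $\mu\leq\nu$. Apply \eqref{eq:window} to each of them with $\gamma=\eps/2$ and $n\tau\geq N$.
\end{proof}

To pass to $V_h$, we need an extension that contains the weight as a factor.

\begin{lem}[Division by the Weight]\label{lem:div}
Let $b\leq2$ and $N>0$. For every $u\in V$ there is $g\in\PW_{(b+\eps)k}$ such that
\begin{equation}
\boxed{\|wg\|+k^{-1}\|g\|+k^N\tn u-wg\tn\lesssim k^\eps\mcN_1(u;b,N)}
\end{equation}
\end{lem}
\begin{proof}
Take $\sigma=\eps/d$ and normalize so that $\mcN_1(u;b,N)=1$. Fix a chart, and write $\widetilde\psi=\psi\circ X$ and $\widetilde w=w\circ X$. Let $\chi$ be slowly varying with $\chi=1$ on $B_{R/2}$. Lemma~\ref{lem:loc}(ii) gives $g_1\in\PW_{b+\eps/3}$ with
\begin{equation}\label{eq:g1}
\|g_1\|\lesssim1,\qquad\|\chi X^*u-g_1\|_{H^1(D)}\lesssim k^{-N}
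\end{equation}

If the chart is not centered on $\Gamma_D$, then $w\gtrsim k^{-\sigma}$ on $\supp\psi$, and $k^{-\sigma}\widetilde\psi/\widetilde w$ is slowly varying. We set $v_\psi=X_*((\widetilde\psi/\widetilde w)g_1)$.

If the chart is centered on $\Gamma_D$, then \eqref{eq:g1} and the trace inequality give $\|g_1\|_{\partial D}\lesssim k^{-N}$. Fix a univariate function $\omega$ of band $\eps/3$ with $\omega(0)=1$, and put
\begin{equation}
g_2(y)=g_1(y)-g_1(y',0)\,\omega(y_d)
\end{equation}
This function belongs to $\PW_{b+2\eps/3}$, vanishes on $\partial D$, and satisfies \eqref{eq:g1}. Let
\begin{equation}
g_3(y)=\frac{g_2(y)}{y_d}=\int_0^1(\partial_dg_2)(y',sy_d)\,ds
\end{equation}
The integrand belongs to $\PW_{b+2\eps/3}$ and has norm $s^{-1/2}\|\partial_dg_2\|$. Hence $g_3$ belongs to the same space, and $\|g_3\|\lesssim1$. Since $w$ vanishes to exactly first order on $\Gamma_D$, the function $k^{-1}\widetilde\psi y_d/\widetilde w$ is slowly varying. We set $v_\psi=X_*((\widetilde\psi y_d/\widetilde w)g_3)$.

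In both cases,
\begin{equation}
\|wv_\psi\|+k^{-1}\|v_\psi\|+k^N\tn\psi u-wv_\psi\tn\lesssim1
\end{equation}
By Lemma~\ref{lem:loc}(iii), this bound remains true when $v_\psi$ is replaced by its part in $\PW_{(b+\eps)k}$. Sum over the $O(k^\eps)$ charts.
\end{proof}

\begin{thm}[Approximation]\label{thm:approx}
For every $t>0$ and $\eps$ there is $\delta\in(0,\eps]$ such that, whenever $(G-1)^p\geq k^t$,
\begin{equation}
\boxed{d_h(u)\lesssim k^{\eps-t}\mcN_1(u;1+\delta,t),\qquad u\in V}
\end{equation}
\end{thm}
\begin{proof}
We may assume that $\eps<t$. Let $\theta=2\pi(1+2\delta)/G$ and $\theta_1=2\pi(1+3\delta)/G$. As $\delta\to0$, the number $q$ in Lemma~\ref{lem:interp} tends to $1/(G-1)<1$. Choose $\delta\leq\eps/2$ so small that $\theta_1<\pi$ and $q\leq(G-1)^{-1+\eps/(2t)}$. Then $q^p\leq k^{\eps/2-t}$.

Take $g\in\PW_{(1+2\delta)k}=\PW_{\theta/h}$ from Lemma~\ref{lem:div}, with $b=1+\delta$, $N=t$, and tolerance $\delta$. The function $wE_h\pi_hg$ belongs to $V_h$. By Lemmas~\ref{lem:interp} and~\ref{lem:Eh},
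\begin{equation}
\tn u-wE_h\pi_hg\tn\lesssim\Big(k^{-t}+q^p+k\frac{C_1^p}{p!}\Big)k^\delta\mcN_1(u;1+\delta,t)
\end{equation}
Since $p\gtrsim\log k$, the factor $C_1^p/p!$ decays faster than any power of $k$.
\end{proof}

\section{Application}\label{sec:app}

In this section we fix $t>0$ and assume that $(G-1)^p\geq k^t$.

\paragraph{The Helmholtz Problem.}
We consider
\begin{equation}\label{eq:helm}
\begin{aligned}
-k^{-2}\Delta u-u&=f&&\text{in }\Omega\\
u&=0&&\text{on }\Gamma_D\\
k^{-1}\partial_nu-i\beta u&=f_\Gamma&&\text{on }\partial\Omega\setminus\Gamma_D
\end{aligned}
\end{equation}
A boundary component with $\beta=0$ is sound-hard, and one with $\beta=1$ carries the impedance condition. With $a=a_1$, the Galerkin method seeks $u_h\in V_h$ such that
\begin{equation}\label{eq:gal}
a(u_h,v)=(f,v)_\Omega+k^{-1}(f_\Gamma,v)_{\partial\Omega},\qquad v\in V_h
\end{equation}
We call $y\in V$ a solution with source $f$ if $a(y,v)=(f,v)_\Omega$ for all $v\in V$. We call it an adjoint solution if $a(v,y)=(v,f)_\Omega$ instead. Complex conjugation interchanges the two notions and preserves $V_h$ and $\mcE(\nu)$. Our assumption on the continuous problem is the usual polynomial bound.
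\begin{description}
\item[A.] There is $m\geq1$ such that, for the wavenumbers considered, every $f\in L^2(\Omega)$ is the source of a unique solution $y$, and $\tn y\tn\lesssim k^m\|f\|_\Omega$.
\end{description}
For the impedance problem, where $\Gamma_D=\emptyset$ and $\beta=1$, Baskin, Spence and Wunsch \cite{BSW} proved on every bounded smooth domain that
\begin{equation}\label{eq:BSW}
\tn u\tn\lesssim k\|f\|_\Omega+\|f_\Gamma\|_{\partial\Omega}
\end{equation}
In that case A holds with $m=1$.

Given $\nu\in(1,2]$, let $\Pi$ be the $L^2(\Omega)$ projection onto $\mcE(\nu)$, and set
\begin{equation}
a_+(u,v)=a(u,v)+2(\Pi u,v)_\Omega
\end{equation}
Expansion in eigenfunctions shows that
\begin{equation}\label{eq:coer}
\re a_+(v,v)\geq\frac{\nu^2-1}{\nu^2+1}\tn v\tn^2,\qquad v\in V
\end{equation}
For $z\in V$ we can therefore define $P_hz\in V_h$ by $a_+(v,z-P_hz)=0$ for all $v\in V_h$. C\'ea's lemma gives $\tn z-P_hz\tn\lesssim d_h(z)$.

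\begin{lem}[Duality]\label{lem:dual}
For every $\eps$ there is $\nu\in(1,2]$ such that every solution or adjoint solution $y$ with source $f\in\mcE(\nu)$ satisfies
\begin{equation}\label{eq:dual1}
\boxed{d_h(y)\lesssim k^{\eps-t}\big(\tn y\tn+\|f\|_\Omega\big)}
\end{equation}
Moreover,
\begin{equation}\label{eq:dual2}
\|\Pi(z-P_hz)\|_\Omega\lesssim k^{\eps-t}\tn z-P_hz\tn,\qquad z\in V
\end{equation}
Assumption A is not needed here.
\end{lem}
\begin{proof}
Theorem~\ref{thm:approx} with tolerance $\eps/3$ provides $\delta_1\leq\eps/3$. Theorem~\ref{thm:ext} with $\mu=1$, $N=t$, and tolerance $\delta_1$ provides $\delta_2\leq\delta_1$. Set $\nu=1+\delta_2/2$. Theorem~\ref{thm:exteig} gives $\mcN_0(f;1+\delta_2,t)\lesssim k^{\eps/3}\|f\|_\Omega$. The three estimates together prove \eqref{eq:dual1}.

For \eqref{eq:dual2}, put $f=\Pi(z-P_hz)$, and let $y\in V$ solve $a_+(y,v)=(f,v)_\Omega$ for all $v\in V$. By \eqref{eq:coer}, $\tn y\tn\lesssim\|f\|_\Omega$. Since $y$ is a solution with source $f-2\Pi y\in\mcE(\nu)$, we have $d_h(y)\lesssim k^{\eps-t}\|f\|_\Omega$. Finally,
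\begin{equation}
\|f\|_\Omega^2=a_+(y,z-P_hz)\lesssim d_h(y)\tn z-P_hz\tn
\end{equation}
which proves \eqref{eq:dual2}.
\end{proof}

\begin{thm}[Quasi-Optimality]\label{thm:main}
Assume A. Let $G>2$ and $(G-1)^p\geq k^t$ with $t>m/2$. Then \eqref{eq:gal} has a unique solution for large $k$, and for every $\eps$,
\begin{equation}\label{eq:main}
\boxed{\tn u-u_h\tn\lesssim\big(1+k^{m-t+\eps}\big)\inf_{v\in V_h}\tn u-v\tn}
\end{equation}
In particular, if $t>m$, the method is quasi-optimal uniformly in $k$, $p$, and the position of the grid.
\end{thm}
\begin{proof}
We may assume that $2\eps<2t-m$. Choose $\nu$ by Lemma~\ref{lem:dual}. Let $u_h$ be any solution of \eqref{eq:gal}, and put $e=u-u_h$. Let $z$ be an adjoint solution with source $f^*$, and write $z'=z-P_hz$. Galerkin orthogonality and the definition of $P_h$ give
\begin{equation}\label{eq:identity}
(e,f^*)_\Omega=a(e,z')=a_+(u-v,z')-2(\Pi e,\Pi z')_\Omega,\qquad v\in V_h
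\end{equation}
Take $f^*=\Pi e$. By A and \eqref{eq:dual1}, $\tn z'\tn\lesssim k^{m-t+\eps}\|\Pi e\|_\Omega$. Using \eqref{eq:dual2} in \eqref{eq:identity}, we find
\begin{equation}
\|\Pi e\|_\Omega^2\lesssim k^{m-t+\eps}d_h(u)\|\Pi e\|_\Omega+k^{m-2t+2\eps}\|\Pi e\|_\Omega^2
\end{equation}
The last term can be absorbed for large $k$, so $\|\Pi e\|_\Omega\lesssim k^{m-t+\eps}d_h(u)$. By \eqref{eq:coer},
\begin{equation}
\tn e\tn^2\lesssim\re a(e,u-v)+2\|\Pi e\|_\Omega^2,\qquad v\in V_h
\end{equation}
This proves \eqref{eq:main}. For $u=0$ the estimate gives uniqueness, and hence existence, of $u_h$.
\end{proof}

The next result covers, for instance, the total field generated by an incoming plane wave.

\begin{cor}[Plane Wave Data]\label{cor:plane}
Under the assumptions of Theorem~\ref{thm:main}, let $f=A_0e^{ik\omega\cdot x}$ and $f_\Gamma=A_1e^{ik\omega\cdot x}$, where $|\omega|=1$ and $A_0,A_1$ belong to a fixed bounded subset of $C_c^\infty(\IR^d)$. Then
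\begin{equation}
\boxed{\tn u-u_h\tn\lesssim k^\eps\big(k^{-t}+k^{m-2t}\big)\big(1+\tn u\tn\big)}
\end{equation}
For the impedance problem with $f=0$, the last factor is bounded by \eqref{eq:BSW}.
\end{cor}
\begin{proof}
Let $\varrho$ be the signed distance to $\partial\Omega$, positive outside $\Omega$. Choose $\chi\in C_c^\infty(\IR)$ with $\chi(0)=1$. For a small $\sigma>0$, put
\begin{equation}
u_1=k\varrho\,\chi(k^{1-\sigma}\varrho)A_1e^{ik\omega\cdot x}
\end{equation}
On $\partial\Omega$ we have $u_1=0$ and $k^{-1}\partial_nu_1=f_\Gamma$. Hence $u-u_1$ is a solution with source $f_1=f+k^{-2}\Delta u_1+u_1$.

Both $u_1$ and $f_1$ have the form $Ae^{ik\omega\cdot x}$, where $A$ has uniformly bounded support and $|\partial^\alpha A|\leq C_\alpha k^{\sigma+(1-\sigma)|\alpha|}$. For any fixed $\delta>0$, the part of $A$ with frequencies $|\xi|>\delta k$ decays in $H^1$ faster than any power of $k$. Therefore
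\begin{equation}
\tn u_1\tn+\mcN_1(u_1;1+\delta,t)+\mcN_0(f_1;1+\delta,t)\lesssim k^\sigma
\end{equation}
Theorems~\ref{thm:ext} and~\ref{thm:approx}, with sufficiently small tolerances and $\sigma$, give $d_h(u)\lesssim k^{\eps/2-t}(1+\tn u\tn)$. Insert this in \eqref{eq:main} with tolerance $\eps/2$.
\end{proof}

\paragraph{The Eigenvalue Problem.}
Let $\lambda_{h,1}\leq\lambda_{h,2}\leq\cdots$ be the Galerkin approximations in $V_h$ of the eigenvalues $\lambda_j$. The number $k=(2/G)(\pi/h)$ now represents a fixed fraction of the Nyquist frequency $\pi/h$.

\begin{thm}[Eigenvalues]\label{thm:eig}
Let $G>2$ and $(G-1)^p\geq k^t$ with $t>0$. Uniformly for all $j$ with $\lambda_j\leq k^2$,
\begin{equation}
\boxed{0\leq\lambda_{h,j}-\lambda_j\lesssim k^{2-2t+\eps}}
\end{equation}
\end{thm}
\begin{proof}
We may assume that $\eps<t$. By Theorems~\ref{thm:exteig} and~\ref{thm:approx}, $d_h(u)\leq\eta\tn u\tn$ for $u\in\mcE(1)$, where $\eta\lesssim k^{\eps/2-t}$.

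The rest is the standard Rayleigh--Ritz estimate, see \cite{KO}. Equip $V$ with the inner product of $\tn\cdot\tn$, and let $T$ be the operator that represents the $L^2$ inner product. Its eigenvalues are $\tau_j=(1+k^{-2}\lambda_j)^{-1}$. Let $P$ and $Q$ be the orthogonal projections onto the span of the first $j$ eigenfunctions and onto $V_h$. Then $QTQ\geq\tau_jQPQ$. The nonzero eigenvalues of $QPQ$ are those of $PQP$, and $PQP\geq(1-\eta^2)P$. The min-max principle therefore gives
\begin{equation}
(1-\eta^2)\tau_j\leq(1+k^{-2}\lambda_{h,j})^{-1}\leq\tau_j
\end{equation}
Since $\tau_j\geq1/2$, the result follows.
\end{proof}

\begin{rem}
Let $ph\to0$, and let $\omega_d$ be the volume of the unit ball. By Weyl's law, Theorem~\ref{thm:eig} covers asymptotically the fraction $\omega_d/G^d$ of all discrete eigenvalues. As $G\to2$, this tends to $\pi/4$ for $d=2$ and to $\pi/6$ for $d=3$. If also $p/\log(1/h)\to\infty$, the errors in these eigenvalues decay faster than any power of $h$.
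\end{rem}

\section{Sharpness}\label{sec:sharp}

\paragraph{The Degree.}
A single wave packet shows that the exponents in Theorem~\ref{thm:main} and Corollary~\ref{cor:plane} are optimal when $m=1$. Fix a ball $B\Subset\Omega$ on which $w=1$, and a function $\chi\in C_c^\infty(\Omega)$ with $\chi=1$ on $B$.

\begin{thm}[Lower Bounds]\label{thm:lower}
Let $G>2$, $t>0$, and $p=\lceil t\log k/\log(G-1)\rceil$. Let $u=\chi e^{ikx_1}$, and let $u_h$ be any solution of \eqref{eq:gal} with the corresponding data. Then $d_h(u)\gtrsim k^{-t}$, and for every $\eps$,
\begin{equation}
\boxed{\|u-u_h\|_\Omega\gtrsim\min\big(k^{1-t},k^{t-\eps}\big)\,d_h(u)}
\end{equation}
\end{thm}
\begin{proof}
Put $k'=k-2\pi/h=-(G-1)k$. Choose a nonzero Gevrey cutoff $\chi_0\geq0$ supported in $B$, with $\|\partial_1^j\chi_0\|\leq C^{j+1}(j!)^2$ for all $j$. Let
\begin{equation}
\Theta=\chi_0\,\big(e^{ik'x_1}-e^{ikx_1}\big)
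\end{equation}
This function vanishes on the planes $x_1\in h\IZ$. For $v\in V_h$, the distribution $\partial_1^{p+1}v$ on $B$ is a measure supported on these planes. Hence $(v,\partial_1^{p+1}\Theta)_\Omega=0$. On the other hand, integration by parts and the Riemann--Lebesgue lemma give
\begin{equation}
|(u,\partial_1^{p+1}\Theta)_\Omega|=k^{p+1}\Big|\int\chi_0\,\big(e^{2\pi ix_1/h}-1\big)\,dx\Big|\gtrsim k^{p+1}
\end{equation}
By the Leibniz rule and $p^3\lesssim k$,
\begin{equation}
\|\partial_1^{p+1}\Theta\|\lesssim(|k'|+Cp^2)^{p+1}\lesssim|k'|^{p+1}
\end{equation}
The Cauchy--Schwarz inequality now yields $d_h(u)\gtrsim(G-1)^{-p-1}\gtrsim k^{-t}$.

Since $u$ has compact support, it is also an adjoint solution. Its source $f=-k^{-2}\Delta u-u$ satisfies $\|f\|_\Omega\lesssim k^{-1}$. Use \eqref{eq:identity} with $z=u$ and $v=P_hu$, and write $\rho=\tn u-P_hu\tn$. By \eqref{eq:coer} and \eqref{eq:dual2},
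\begin{equation}
\rho^2\lesssim\|u-u_h\|_\Omega\big(k^{-1}+k^{\eps-t}\rho\big)
\end{equation}
Since $\rho\geq d_h(u)\gtrsim k^{-t}$, division by $\rho$ gives $d_h(u)\lesssim(k^{t-1}+k^{\eps-t})\|u-u_h\|_\Omega$.
\end{proof}

Thus uniform quasi-optimality fails for every $0<t<1$. For the impedance problem with this choice of $p$, the best constant in \eqref{eq:main} is $k^{1-t+o(1)}$ for $1/2<t\leq1$ and is bounded for $t>1$. The wave packet has data of the form in Corollary~\ref{cor:plane}, and $\tn u\tn\sim1$. Its error is at least $c(k^{-t}+k^{1-2t})$ for $t>1/2$. For $t\leq1/2$ its error does not decay at any algebraic rate.

\paragraph{The Mesh Size.}
Below two elements per wavelength, raising the degree does not help as long as the B-spline supports remain small.

\begin{lem}[The Nyquist Limit]Let $0<G<2$ and $ph\to0$. Let $Q\subset\Omega$ be a cube of fixed side length with edges parallel to the axes. Then
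\begin{equation}
\boxed{\sup_{|\omega|=1}\ \inf_{v\in V_h}\|e^{ik\omega\cdot x}-v\|_Q^2\geq\big(1-G/2-o(1)\big)|Q|}
\end{equation}
\end{lem}
\begin{proof}
Let $L$ be the side length. For each integer $n$ with $|n|\leq kL/(2\pi)$, choose a unit vector $\omega$ with $k\omega_1=2\pi n/L$. This gives $N_0\geq2L/(Gh)-1$ plane waves. On each segment that crosses $Q$ parallel to the $x_1$ axis, they are orthogonal and have squared norm $L$. The restriction of $V_h$ to the segment has dimension at most $N_1=L/h+p+2$. By Bessel's inequality, the squared distances from the waves to this space sum to at least $(N_0-N_1)L$. Integrate over the segments and divide by $N_0$.
\end{proof}

\section{Conclusions}

On smooth domains, trimmed splines of maximal regularity have the following properties.
\begin{itemize}
\item \emph{No loss of resolution.} Any fixed number $G>2$ of unknowns per wavelength is sufficient, as on the infinite grid. This holds for every cut configuration, with or without the discrete extension.
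\item \emph{A sharp rule for the degree.} For the impedance problem, the threshold for uniform quasi-optimality is $(G-1)^p\approx k$. The threshold for algebraic decay of the error is $(G-1)^{2p}\approx k$. Both are determined up to arbitrarily small powers of $k$.
\item \emph{Limits of the analysis.} The results are asymptotic, and we do not estimate $k_0$ or decide the borderline case $t=1$. We assume constant coefficients and exact integration, and we do not bound the dependence of the condition number on $p$. Domains with corners are not covered.
\end{itemize}

\end{document}
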